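\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\rm G}}
\newcommand{\M}{{\rm M}}
\newcommand{\U}{{\rm U}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\hh}{{\rm ht}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cP}{{\cal P}}
\newcommand{\ul}{{\underline\lambda}}

\begin{document}
\title{Equidimensionality of convolution fibers\\ and positive tropical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A {\it cyclic convolution variety} is the space of closed polygons with given side lengths in the affine Grassmannian of a reductive group $\G$. Goncharov and Shen parametrised its components of top dimension by positive tropical points.

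We prove that in types $D_n$, $E_6$ and $E_7$ there are no other components. So the positive tropical points parametrise all irreducible components, for all side lengths. This was known in type $A$, and it fails for every group which is not simply laced. Type $E_8$ is reduced to $35$ explicit varieties, and remains open.

It follows that in these types a structure constant of the spherical Hecke algebra vanishes exactly when the corresponding tensor product multiplicity does. This gives the saturation factors $6$ for $E_6$ and $12$ for $E_7$, in place of $36$ and $144$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Positive tropical points and irreducible components}

Let $\G$ be a split reductive group, and $\G^L$ its Langlands dual. Put $\cK=\C((t))$, $\cO=\C[[t]]$ and $\Gr=\G(\cK)/\G(\cO)$. The relative position of two points $A,B\in\Gr$ is a dominant coweight $d(A,B)$. For a sequence $\ul=(\lambda_1,\ldots,\lambda_n)$ of dominant coweights, $n\geq 3$, set
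$$
\Gr_{c(\ul)}:=\{(L_1,\ldots,L_n)~|~L_1=L_{n+1}=[1],~~d(L_i,L_{i+1})=\lambda_i\}.
$$
The dimension of this variety is at most $\hh(\ul):=\langle\rho,\lambda_1+\ldots+\lambda_n\rangle$. Components of exactly this dimension are called {\it top components}. They give a basis of $(V_{\lambda_1}\otimes\ldots\otimes V_{\lambda_n})^{\G^L}$ \cite{MV}.

Goncharov and Shen defined a potential ${\cal W}$ on the space ${\rm Conf}_n({\cal A})$ of configurations of decorated flags. Let ${\bf C}_\ul$ be the set of integral tropical points $l$ of this space which have side lengths $\ul$ and satisfy ${\cal W}^t(l)\geq0$. Each of them defines an irreducible cycle ${\cal M}_l$. The main theorem of their paper \cite[Theorem 2.20]{GS} says that $l\mapsto{\cal M}_l$ is a bijection
\begin{equation}\label{GS}
{\bf C}_\ul\stackrel{\sim}{\longrightarrow}\{\mbox{closures of the top components of }\Gr_{c(\ul)}\}.
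\end{equation}
It gives no information on components of smaller dimension. Our main result is the following.

\begin{theorem}\label{main}
Assume that every simple factor of $\G$ is of type $A$, $D$, $E_6$ or $E_7$. Then, for any $\ul$, every irreducible component of $\Gr_{c(\ul)}$ has dimension $\hh(\ul)$. So $l\mapsto{\cal M}_l$ is a bijection
$$
{\bf C}_\ul\stackrel{\sim}{\longrightarrow}\{\mbox{\rm closures of all irreducible components of }\Gr_{c(\ul)}\}.
$$
\end{theorem}

The list of types is the largest possible, except perhaps for $E_8$. We number the fundamental coweights $\varpi_i$ as in Bourbaki.

\begin{theorem}\label{rest}
i) If $\G$ is not simply laced, then some $\Gr_{c(\ul)}$ is non-empty and has no top components.

ii) Let $\G$ be of type $E_8$. The conclusion of Theorem \ref{main} holds if all but at most two of the $\lambda_i$ lie in the semigroup generated by $\varpi_1,\varpi_7,\varpi_8$. It holds for all $\ul$ if and only if it holds for the $35$ triples $(\varpi_a,\varpi_b,\varpi_c)$ with $2\leq a\leq b\leq c\leq6$.
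\end{theorem}

We expect Theorem \ref{main} to hold for $E_8$ as well, but we have not proved it.

\paragraph{Earlier work.}
Haines \cite{H1} proved equidimensionality when the $\lambda_i$ are sums of minuscule coweights. This covers type $A$, where Kamnitzer \cite{K} labelled the components by hives. In the other types it covers at most three of the fundamental coweights. For general $\G$ the fibers are paved by products of affine lines and punctured affine lines \cite{H2}, and the bases given by top components are studied in \cite{BGL}. Neither result bounds the dimension of a component from below.

Examples as in Theorem \ref{rest} i) were found by Kapovich, Leeb and Millson \cite{KLM} in types $B_2$ and $G_2$. We include that statement only to show that the hypothesis is needed. For comparison, the analogous varieties attached to nilpotent orbits and partial flags fail to be equidimensional already in type $D_4$ \cite{Sp}.

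\subsection{Hecke algebras and saturation}

The variety $\Gr_{c(\ul)}$ is non-empty if and only if the corresponding structure constant of the spherical Hecke algebra is non-zero \cite{KLM}. Theorem \ref{main} turns this into a condition on representations.

\begin{corollary}\label{hecke}
For $\G$ as in Theorem \ref{main},
$$
\Gr_{c(\ul)}\neq\emptyset~\Longleftrightarrow~{\bf C}_\ul\neq\emptyset~\Longleftrightarrow~(V_{\lambda_1}\otimes\ldots\otimes V_{\lambda_n})^{\G^L}\neq0.
$$
\end{corollary}

\begin{corollary}
Let $\G$ be adjoint of type $D_n$, $E_6$ or $E_7$, and put $k=2$, $6$ or $12$ respectively. Suppose that $\lambda+\mu+\nu$ is in the root lattice of $\G^L$, and that $(V_{N\lambda}\otimes V_{N\mu}\otimes V_{N\nu})^{\G^L}\neq0$ for some $N\geq1$. Then $(V_{k\lambda}\otimes V_{k\mu}\otimes V_{k\nu})^{\G^L}\neq0$.
\end{corollary}

\begin{proof}
The number $k$ is the least common multiple of the coefficients of the highest root. The saturation theorem for Hecke algebras \cite{KLM} says the following: if $\lambda+\mu+\nu$ is in the coroot lattice of $\G$ and $\Gr_{c(N\lambda,N\mu,N\nu)}\neq\emptyset$, then $\Gr_{c(k\lambda,k\mu,k\nu)}\neq\emptyset$. Now use Corollary \ref{hecke}.
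\end{proof}

Kapovich and Millson \cite{KM} proved this with $k^2$ in place of $k$. The factor $2$ was obtained by Sam \cite{S} for the representations of ${\rm SO}_{2n}$. The conjectural factor is $1$; see \cite{KKM}, \cite{Ki} for type $D$ in small rank.

\subsection{The method}

Cutting polygons, as in \cite{H1}, reduces Theorem \ref{main} to triangles with a fundamental side. We treat these by two arguments.

\begin{enumerate}
\item {\it Torus actions.} A triangle with a short side is fixed by a large torus. At a smooth point, the tangent space splits into pieces which belong to Levi subgroups. So the dimension can be found by induction on the rank.

\item {\it Midpoints.} A side of length $2\varpi_j-\alpha_j^\vee$ can be broken into two sides of length $\varpi_j$, and the break point moves in a projective line. This forces every component to have dimension at least $\hh(\ul)-1$. A parity argument at the midpoint of the side excludes the value $\hh(\ul)-1$.
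\end{enumerate}

\paragraph{Organization of the paper.}
Section \ref{s2} contains the reductions which are valid for any $\G$. The two arguments above occupy Sections \ref{s3} and \ref{s4}. The theorems are proved in Section \ref{s5}.

\section{Polygons in the affine Grassmannian}\label{s2}

\subsection{Basic notations}

All varieties are reduced, and $\dim_yY$ is the largest dimension of a component of $Y$ through $y$. Let ${\rm H}$ be a maximal torus, $\Phi$ the set of roots, $W$ the Weyl group, ${\rm P}$ the coweight lattice, and $x_\gamma$ the root homomorphisms. For $\xi\in{\rm P}$ put
$$
\hh(\xi):=\frac14\sum_{\gamma\in\Phi}|\langle\gamma,\xi\rangle|.
$$
This function is $W$-invariant, and equals $\langle\rho,\xi\rangle$ for dominant $\xi$. The orbit $\Gr_\xi=\G(\cO)t^\xi$ has dimension $2\hh(\xi)$. We write $\hh(A,B):=\hh(d(A,B))$. The group
$$
\U_{\gamma,k}:=x_\gamma(\C t^k)
$$
fixes the point $t^\xi$ if and only if $k\geq\langle\gamma,\xi\rangle$.

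Each connected component of $\Gr$ is a product of components of the affine Grassmannians of the simple factors of the adjoint group. Accordingly, each variety considered below is either empty or a product of the similar varieties for these factors.

\subsection{The defect}

\begin{definition}
Let $T$ be a polygon with sides $\ul$, translated so that its first vertex is $[1]$. Its {\rm defect} is
$$
\delta(T):=\hh(\ul)-\dim_T\Gr_{c(\ul)}\geq0.
$$
A dominant coweight is {\rm good} if all triangles with a side of this length have defect zero. The group $\G$ is {\rm pure} if all dominant coweights are good.
\end{definition}

The variety $\Gr_{c(\ul)}$ is a homogeneous bundle over $\Gr_{\lambda_1}$, whose fiber consists of the polygons with both $L_1$ and $L_2$ fixed. This fiber is symmetric in $L_1$ and $L_2$. So the defect does not depend on the first vertex or on the orientation. For a triangle $T=(A,B,C)$, the variety of positions of $C$, with $A$, $B$ and the side lengths fixed, has at $C$ the dimension
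\begin{equation}\label{third}
\hh(A,C)+\hh(B,C)-\hh(A,B)-\delta(T).
\end{equation}
A general point of a component lies on no other component. So Theorem \ref{main} says that $\delta$ vanishes identically. The next lemma is essentially the argument of \cite{H1}.

\begin{lemma}\label{cut}
i) If a diagonal cuts $T$ into $T'$ and $T''$, then $\delta(T)\leq\delta(T')+\delta(T'')$.

ii) Let $d(A,B)=\lambda'+\lambda''$ with $\lambda',\lambda''$ dominant. Let $L$ be the unique point with $d(A,L)=\lambda'$ and $d(L,B)=\lambda''$. Then $\delta(A,B,C)\leq\delta(A,L,C)+\delta(L,B,C)$.

In particular, a sum of good coweights is good, and for a pure group all polygons have defect zero.
\end{lemma}

\begin{proof}
i) Let the diagonal start at $L_1$ and have length $\kappa$. The polygons whose diagonal has this length form the fiber product over $\Gr_\kappa$ of the varieties for $T'$ and $T''$. Both are homogeneous bundles. So the fiber product has dimension $\hh(\ul)-\delta(T')-\delta(T'')$ at $T$.

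ii) The convolution map for $(\lambda',\lambda'')$ is an isomorphism over the open orbit $\Gr_{\lambda'+\lambda''}$. Hence the triangles $(A,B,C)$ form an open subset of the variety of quadrilaterals $(A,L,B,C)$. Apply i).
\end{proof}

\subsection{Reduction to fundamental triangles}

\begin{proposition}\label{fund}
Let $\G$ be simple and adjoint, and let all its proper Levi subgroups be pure. If $\G$ is not pure, then there is a triangle of positive defect whose three sides are fundamental coweights.
\end{proposition}

\begin{proof}
Among the triangles of positive defect, take $T=(A,B,C)$ with the least perimeter $\hh(A,B)+\hh(B,C)+\hh(C,A)$. No side is zero, since a triangle with two equal vertices has defect zero.

Suppose that $\lambda:=d(A,B)$ is a sum of two non-zero dominant coweights $\lambda'$ and $\lambda''$. Take $L$ as in Lemma \ref{cut}. By symmetry we may assume $\delta(A,L,C)>0$. Put $\mu:=d(B,C)$. We have $d(L,C)\leq\lambda''+\mu$ in the dominance order, and minimality of the perimeter forces equality.

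Move $(A,L,B)$ to $(t^{-\lambda'},[1],t^{\lambda''})$. Then $C=gt^{\lambda''+\mu}$, where $g$ fixes $L$ and $B$. Let $\M$ be the centraliser of $\lambda''$, which is a proper standard Levi subgroup. The Iwahori factorisation gives $g=g_+mg_-$. Here $m\in\M(\cO)$, the factors $g_\pm$ are $\cO$-points of the positive and negative unipotent radicals, and all three factors fix $L$ and $B$. The element $g_+$ fixes $A$, and $g_-$ fixes $t^{\lambda''+\mu}$. After applying $g_+^{-1}$, the triangle therefore lies in $\Gr_\M$.

Its sides in $\Gr_\M$ are $d_\M(A,B)=\lambda$, $d_\M(B,C)=\mu$ and $d_\M(A,C)=\lambda+\mu-\beta$, where $\beta$ is a sum of simple coroots of $\M$. The last coweight is dominant for $\G$, because $\beta$ pairs non-positively with the simple roots outside $\M$. Since $\M$ is pure, the vertex $B$ moves in $\Gr_\M$, with $A$ and $C$ fixed, in a family of dimension $\langle\rho_\M,\beta\rangle=\langle\rho,\beta\rangle$. By (\ref{third}) this gives $\delta(T)=0$, a contradiction.
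\end{proof}

\section{Ruled triangles and torus actions}\label{s3}

In Sections \ref{s3} and \ref{s4} the group is simply laced. We identify roots with coroots, so that $\langle\gamma,\gamma\rangle=2$.

\subsection{Ordinary and ruled triangles}

For $x\in{\rm P}\otimes\R$, let $\cP_x$ be the parahoric subgroup generated by ${\rm H}(\cO)$ and the groups $x_\gamma(t^k\cO)$ with $k\geq\langle\gamma,x\rangle$. We use the following standard facts \cite{BT}.

\begin{itemize}
\item One has $\cP_x=\G_x\ltimes\cP_x^+$, where $\cP_x^+$ is prounipotent. The reductive group $\G_x$ is generated by ${\rm H}$ and the $\U_{\gamma,k}$ with $k=\langle\gamma,x\rangle$. Its Weyl group $W_x$ is generated by the affine reflections which fix $x$.

\item The orbits of $\cP_x$ on $\Gr$ are the $\cP_xt^\xi$, where $\xi\in{\rm P}$ is taken modulo $W_x$.

\item The stabiliser in $\cP_x$ of finitely many points $t^\xi$ is connected. It is generated by ${\rm H}(\cO)$ and the groups $x_\gamma(t^k\cO)$ which it contains.
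\end{itemize}

For $\xi,\eta,\lambda\in{\rm P}$ put
$$
Y_x(\xi,\eta,\lambda):=\{(A,B)\in\cP_xt^\xi\times\cP_xt^\eta~|~d(A,B)\in W\lambda\}.
$$
These are the triangles in the building with a vertex at $x$. We need two cases.

\paragraph{Ordinary triangles.}
Here $x=0$, and $Y_0$ is a cyclic convolution variety. Put
$$
e_0(\xi,\eta,\lambda):=\hh(\xi)+\hh(\eta)+\hh(\lambda).
$$

\paragraph{Ruled triangles.}
Here $x=\alpha/2$ for a root $\alpha$, and $\langle\alpha,\xi\rangle=\langle\alpha,\eta\rangle=1$. The orbit
$$
\ell:=\cP_x\cdot[1]
$$
is a projective line through $[1]$ and $t^\alpha$. It is also an orbit of the rank one subgroup generated by $\U_{\alpha,1}$ and $\U_{-\alpha,-1}$. This subgroup fixes $t^\xi$ and $t^\eta$.

The set $\Psi:=\{\gamma\in\Phi~|~\langle\gamma,\alpha\rangle=1\}$ is a disjoint union of pairs $\{\gamma,\alpha-\gamma\}$. Let $m$ be the number of these pairs. Since $\langle\alpha,\xi\rangle=1$, the subset
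$$
\Psi_\xi:=\{\gamma\in\Psi~|~\langle\gamma,\xi\rangle>0\}
$$
contains exactly one root of each pair. Put
$$
e_x(\xi,\eta,\lambda):=\hh(\xi)+\hh(\eta)+\hh(\lambda)-1-|\Psi_\xi\cup\Psi_\eta|.
$$

\begin{lemma}\label{flat}
In both cases the $\cP_x$-orbit of $(t^\xi,t^\eta)$ has dimension $e_x(\xi,\eta,\eta-\xi)$. In particular, in the ruled case $\dim\cP_xt^\xi=2\hh(\xi)-1-m$.
\end{lemma}

\begin{proof}
Put $a=\langle\gamma,\xi\rangle$, $b=\langle\gamma,\eta\rangle$ and $c=\lceil\langle\gamma,x\rangle\rceil$. The root $\gamma$ contributes $\max(a,b,c)-c$ to the dimension. For $x=0$ the roots $\pm\gamma$ together contribute $\frac12(|a|+|b|+|a-b|)$, as required. When we pass to $x=\alpha/2$, the contribution drops by one for $\gamma=\alpha$ and for $\gamma\in\Psi_\xi\cup\Psi_\eta$. For the other roots it is unchanged.
\end{proof}

\begin{lemma}\label{parity}
In the ruled case, $e_x(\xi,\eta,\lambda)$ changes by an even integer if $\xi$ or $\eta$ is replaced by a $W_x$-conjugate.
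\end{lemma}

\begin{proof}
The group $W_x$ is generated by the reflection in the wall $\alpha=1$, which fixes $\xi$, and by the reflections $s=s_\beta$ in the roots $\beta\perp\alpha$. We have $\Psi_{s\xi}=s\Psi_\xi$. The number $|\Psi_\xi\cup\Psi_\eta|-m$ counts the pairs on which $\Psi_\xi$ and $\Psi_\eta$ differ. So it suffices to show that $\Psi_\xi\setminus s\Psi_\xi$ has an even number of elements.

The involution $\gamma\mapsto\alpha-s\gamma$ preserves this set. A fixed point would satisfy $2\gamma-\alpha=\langle\gamma,\beta\rangle\beta$. The left side has square length $6$, and the right side at most $2$. So there are no fixed points.
\end{proof}

\begin{definition}
Let $\langle\alpha,\xi\rangle=1$ and $x=\alpha/2$. The pair $(\alpha,\xi)$ is {\rm even} if every component of every ruled variety $Y_x(\xi,\eta,\lambda)$ has dimension congruent to $e_x(\xi,\eta,\lambda)$ modulo $2$. The group $\G$ is {\rm even} if it is pure and all such pairs are even.
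\end{definition}

A group is pure, or even, as soon as all simple factors of its adjoint group are.

\begin{lemma}\label{split}
Let $\G$ be pure and adjoint. To prove that $\G$ is even, it suffices to check the congruence when each of the pairs $(\alpha,\xi)$ and $(\alpha,\eta)$ is $W$-conjugate to a pair of the form $(\alpha_i,\varpi_i)$.
\end{lemma}

\begin{proof}
By symmetry it is enough to make this reduction for $\xi$, keeping $\eta$. Use $W$ to make $\xi$ dominant, and then the stabiliser of $\xi$ to minimise the height of $\alpha$. Exactly one simple root $\alpha_i$ in the support of $\alpha$ pairs non-trivially with $\xi$, and its coefficient is $1$. The others pair non-positively with $\alpha$, by minimality. So $2=\langle\alpha,\alpha\rangle\leq\langle\alpha,\alpha_i\rangle$, that is, $\alpha=\alpha_i$.

Thus $\xi=\varpi_i+\xi'$ with $\xi'$ dominant. Both $\Psi_\xi$ and $\Psi_{\varpi_i}$ consist of the positive roots in $\Psi$.

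Since $\varpi_i-x$ and $\xi'$ are dominant, every $\U_{\gamma,k}\subset\cP_x$ which fixes $t^\xi$ also fixes $t^{\varpi_i}$. So the map $gt^\xi\mapsto(gt^{\varpi_i},gt^\xi)$ embeds $\cP_xt^\xi$ into the irreducible variety
$$
\{(A',A)~|~A'\in\cP_xt^{\varpi_i},~d(A',A)=\xi'\}.
$$
By Lemma \ref{flat} the dimensions agree, so the image is open. Hence $Y_x(\xi,\eta,\lambda)$ is open in the corresponding variety of triples $(A',A,B)$.

Stratify the latter by $\kappa=d(A',B)$. A stratum is a fiber bundle over $Y_x(\varpi_i,\eta,\kappa)$. By purity, all components of the fiber have dimension
$$
\hh(\xi')+\hh(\lambda)-\hh(\kappa)=e_x(\xi,\eta,\lambda)-e_x(\varpi_i,\eta,\kappa).
$$
Every component of the variety of triples is the closure of a component of a stratum. The Lemma follows.
\end{proof}

\subsection{Induction on the rank}

We say that a point of $Y_x(\xi,\eta,\lambda)$ has {\it rank at most $r$} if its $\cP_x$-orbit meets $\Gr_\M\times\Gr_\M$ for some Levi subgroup $\M\supset{\rm H}$ of semisimple rank at most $r$. In the ruled case we require that $\alpha$ is a root of $\M$.

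\begin{proposition}\label{torus}
Suppose that all points of $Y=Y_x(\xi,\eta,\lambda)$ have rank at most $r$.

i) Let $x=0$. If all Levi subgroups of semisimple rank at most $r+1$ are pure, then every component of $Y$ has dimension $e_0(\xi,\eta,\lambda)$.

ii) Let $Y$ be ruled. If all these subgroups are even, then every component of $Y$ has dimension congruent to $e_x(\xi,\eta,\lambda)$ modulo $2$.
\end{proposition}

\begin{proof}
Take a smooth point $y=(A,B)$ of $Y$ on a given component. Since $\cP_x$ is connected, we may assume that $A,B\in\Gr_\M$. Replace $\xi,\eta$ by $W_x$-conjugates, and $\lambda$ by a $W$-conjugate, so that $y$ lies in the variety $Y^\M$ defined for $\M$ by the same data. This does not change $e_0$. By Lemma \ref{parity}, it does not change $e_x$ modulo $2$.

Let $\M'\supset\M$ be a Levi subgroup with connected center $S'$. The fixed locus of $S'$ in $\Gr$ is $\Gr_{\M'}$. Its fixed locus in an orbit of a parahoric subgroup containing ${\rm H}$ is a finite union of orbits of the corresponding subgroup for $\M'$. Each of them is open in the fixed locus, as the tangent spaces agree. Apply this to $\cP_xt^\xi$, to $\cP_xt^\eta$ and to $\Gr_\lambda$. It follows that the fixed locus $Y^{S'}$ coincides with $Y^{\M'}$ near $y$. Since $y$ is a smooth point,
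$$
\dim(T_yY)^{S'}=\dim_yY^{\M'}.
$$

Every root outside $\M$ belongs to exactly one Levi subgroup $\M'\supset\M$ whose semisimple rank is larger by one. The weights of the connected center of $\M$ on $T_yY$ are restrictions of roots. Summing over these $\M'$, we get
\begin{equation}\label{borel}
\dim_yY=\dim_yY^\M+\sum_{\M'}\bigl(\dim_yY^{\M'}-\dim_yY^\M\bigr).
\end{equation}
The number $e_x(\xi,\eta,\lambda)$ is a sum of terms indexed by the roots. Its analog for $\M$ or $\M'$ is the partial sum over the roots of that subgroup. So these numbers satisfy (\ref{borel}) as well, and both claims follow.
\end{proof}

Identity (\ref{borel}) is Borel's formula for torus actions \cite{Bo}. To bound the rank we use a normal form.

\begin{lemma}\label{normal}
Every point of $Y_x(\xi,\eta,\lambda)$ is $\cP_x$-conjugate to a pair $(ut^\xi,t^{\eta'})$, where
\begin{equation}\label{u}
\eta'\in W_x\eta,\qquad u\in\prod_{\langle\gamma,x\rangle<k<\langle\gamma,\xi\rangle}\U_{\gamma,k}.
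\end{equation}
All roots $\gamma$ in this product satisfy $\langle\gamma,\xi-x\rangle>1$. Let ${\rm K}\subset\G_x$ be the Levi subgroup whose roots are those orthogonal to $\xi-x$. Then some Borel subgroup of ${\rm K}$ containing ${\rm H}$ fixes both $t^\xi$ and $t^{\eta'}$.
\end{lemma}

\begin{proof}
Move the second point to $t^\eta$. Its stabiliser contains a Borel subgroup of $\G_x$ containing ${\rm H}$. The orbit $\cP_xt^\xi$ fibers over a flag variety of $\G_x$, and the fibers are the $\cP_x^+$-orbits. By the Bruhat decomposition we can move the first point into $\cP_x^+t^{w\xi}$ for some $w\in W_x$. Now apply a representative of $w^{-1}$, and note that $\cP_x^+t^\xi$ is parametrised by the product in (\ref{u}).

The inequality follows from $\langle\gamma,x\rangle<k\leq\langle\gamma,\xi\rangle-1$. The group ${\rm K}$ fixes $t^\xi$, and the stabiliser of $t^{\eta'}$ in ${\rm K}$ is parabolic.
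\end{proof}

So the rank of a point is at most the dimension of the span of the roots occurring in $u$, together with $\alpha$ in the ruled case. We may first simplify $u$ by conjugating it by the above Borel subgroup of ${\rm K}$.

\begin{corollary}\label{minus}
A minuscule coweight $\xi$ is good, and every pair $(\alpha,\xi)$ with $\langle\alpha,\xi\rangle=1$ is even. Groups of type $A$ are pure and even.
\end{corollary}

\begin{proof}
The vector $\xi-x$ is either $\xi$ or $\frac12(\xi+s_\alpha\xi)$, so the product in (\ref{u}) is empty. Thus $Y_x$ is a finite union of orbits as in Lemma \ref{flat}, and the first claim follows from Lemmas \ref{flat} and \ref{parity}. In type $A$ all fundamental coweights are minuscule. Apply Lemmas \ref{cut} and \ref{split}.
\end{proof}

\section{The midpoint of a side}\label{s4}

\begin{proposition}\label{mid}
Let $\G$ be adjoint. If $\varpi_j$ is good and $(\alpha_j,\varpi_j)$ is even, then $2\varpi_j-\alpha_j$ is good.
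\end{proposition}

\begin{proof}
Write $\omega=\varpi_j$, $\alpha=\alpha_j$, $x=\alpha/2$ and $\lambda=2\omega-\alpha$. The coweight $\lambda$ is dominant, and $\hh(\lambda)=2\hh(\omega)-1$. Put
$$
A=t^{\alpha-\omega},\qquad B=t^\omega.
$$
Then $d(A,B)=\lambda$, and $d(A,L)=d(L,B)=\omega$ for every $L$ on the line $\ell=\cP_x\cdot[1]$. Let $C$ be a general point of a component of
$$
X:=\{C'\in\Gr~|~d(A,C')=\mu,~d(B,C')=\nu\}.
$$
Put $\delta=\delta(A,B,C)$, and assume that $\delta>0$.

\paragraph{Step 1. The defect is $1$, and $d(L,C)$ does not depend on $L\in\ell$.}
Fix $A$ and $C$, and let the second vertex vary. The variety
$$
Z:=\{(L',B')~|~d(A,L')=d(L',B')=\omega\}
$$
is smooth of dimension $4\hh(\omega)$. Let $D\subset Z$ be the orbit of $([1],B)$ under the stabiliser of $A$. By Lemma \ref{flat} it has dimension $2\hh(\omega)+\hh(\lambda)$, so it is a smooth locally closed divisor. The fiber of $D$ over $B$ has dimension one, is an orbit of a connected group, and contains $\ell$. So it equals $\ell$.

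Let $X'$ be the variety of $B'$ with $d(A,B')=\lambda$ and $d(B',C)=\nu$. By (\ref{third}),
$$
\dim_BX'=N-\delta,\qquad N:=\hh(\lambda)+\hh(\nu)-\hh(\mu).
$$
Take $L\in\ell$, and put $\kappa=d(L,C)$. Let $Z_\kappa\subset Z$ be given by $d(L',C)=\kappa$ and $d(B',C)=\nu$. Since $\omega$ is good, formula (\ref{third}), applied first to $L'$ and then to $B'$, shows that all components of $Z_\kappa$ have dimension
$$
\bigl(\hh(\omega)+\hh(\kappa)-\hh(\mu)\bigr)+\bigl(\hh(\omega)+\hh(\nu)-\hh(\kappa)\bigr)=N+1.
$$
Therefore $Z_\kappa\cap D$ has dimension at least $N$ at $(L,B)$. It maps to $X'$, and the fiber over $B$ is $\ell_\kappa:=\{L'\in\ell~|~d(L',C)=\kappa\}$. Hence
$$
0<\delta\leq\dim_L\ell_\kappa\leq1.
$$
This holds for every $L\in\ell$. So $\delta=1$, and every non-empty $\ell_\kappa$ is dense in $\ell$. Thus only one value of $\kappa$ occurs.

\paragraph{Step 2. The defect is even.}
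Let $C\in\cP_xt^\eta$. The line $\ell$ is stable under $\cP_x$, so Step 1 gives $d([1],t^\eta)=d(t^\alpha,t^\eta)$. Then $\eta$ and $\eta-\alpha$ have the same length, that is, $\langle\alpha,\eta\rangle=1$. Consider the fiber product
$$
Y:=Y_x(\alpha-\omega,\eta,\mu)\times_{\cP_xt^\eta}Y_x(\omega,\eta,\nu).
$$
The map $-s_\alpha$ takes $(\alpha,\omega)$ to $(\alpha,\alpha-\omega)$, and it is induced by an automorphism of $\G$. So both pairs are even. The sets $\Psi_\omega$ and $\Psi_{\alpha-\omega}$ are complementary, whence
$$
|\Psi_{\alpha-\omega}\cup\Psi_\eta|+|\Psi_\omega\cup\Psi_\eta|=3m.
$$
Both factors of $Y$ are homogeneous bundles over $\cP_xt^\eta$, which has dimension $2\hh(\eta)-1-m$. So every component of $Y$ has dimension congruent modulo $2$ to
\begin{equation}\label{dimY}
2\hh(\omega)+\hh(\mu)+\hh(\nu)-1-2m.
\end{equation}

By Lemma \ref{flat}, the orbit $\cP_x\cdot(A,B)$ has dimension $4\hh(\omega)-2-2m$. This is also the dimension of $\cP_xA\times\cP_xB$, so the orbit is open there. Its preimage in $Y$ is thus open, and it is a homogeneous bundle with fiber $X\cap\cP_xt^\eta$. Subtracting from (\ref{dimY}), we see that every component of this fiber has dimension congruent to
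$$
\hh(\mu)+\hh(\nu)-2\hh(\omega)+1=\hh(\mu)+\hh(\nu)-\hh(\lambda).
$$
Only finitely many $\cP_x$-orbits meet $X$, and $C$ is general. So $X\cap\cP_xt^\eta$ contains a neighbourhood of $C$ in $X$. By (\ref{third}) the defect is even, which contradicts Step 1.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{rest}}\label{s5}

Until Section \ref{last} the group $\G$ is simple, adjoint and simply laced. By Lemma \ref{cut} and (\ref{GS}), Theorem \ref{main} amounts to purity. Type $A$ is covered by Corollary \ref{minus}.

\subsection{The highest root}

\begin{lemma}\label{theta}
Let $\G$ be of type $D$ or $E$, and let $\theta=\varpi_j$ be the highest root. Then $\theta$ is good and $(\alpha_j,\theta)$ is even.
\end{lemma}

\begin{proof}
Apply Lemma \ref{normal} with $\xi=\theta$. For $x=0$ only the root $\theta$ occurs in $u$. For $x=\alpha_j/2$, the vector $\xi-x$ is the average of the roots $\theta$ and $\theta-\alpha_j$, so only these two roots occur. Their span contains $\alpha_j$. In both cases all points have rank at most $2$. Levi subgroups of semisimple rank at most $3$ have only factors of type $A$. So Proposition \ref{torus} applies.
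\end{proof}

\subsection{Type $D$}

We write the roots of $D_n$ as $\pm\epsilon_a\pm\epsilon_b$.

\begin{proposition}
Groups of type $D_n$ are pure.
\end{proposition}

\begin{proof}
Use induction on $n$, starting from $D_3=A_3$. The coweights $\varpi_{n-1}$ and $\varpi_n$ are minuscule. Let $\xi=\varpi_k=\epsilon_1+\ldots+\epsilon_k$ with $k\leq n-2$, and let $x=0$. The roots in (\ref{u}) are the $\epsilon_a+\epsilon_b$ with $a<b\leq k$. So all points have rank at most $n-2$. All proper Levi subgroups are pure by induction. By Proposition \ref{torus}, $\varpi_k$ is good. Now apply Lemma \ref{cut}.
\end{proof}

\begin{proposition}\label{D5}
Groups of types $D_4$ and $D_5$ are even.
\end{proposition}

\begin{proof}
By Lemma \ref{split}, Corollary \ref{minus} and Lemma \ref{theta}, only one case is left. In it the type is $D_5$, and
$$
\alpha=\epsilon_3-\epsilon_4,\qquad\xi=\epsilon_1+\epsilon_2+\epsilon_3,\qquad\eta\in W\xi.
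$$
The product (\ref{u}) consists of five commuting groups:
$$
\U_{\epsilon_a+\epsilon_3,1},\quad\U_{\epsilon_a+\epsilon_4,0}\quad(a=1,2),\qquad\mbox{and}\qquad\U_{\epsilon_1+\epsilon_2,1}.
$$
The coordinates of $\eta'$ lie in $\{0,\pm1\}$, and $(\eta'_3,\eta'_4)$ is $(0,-1)$ or $(1,0)$.

If $(\eta'_3,\eta'_4)=(0,-1)$, the first four groups fix $t^{\eta'}$. So we can remove the first four components of $u$.

If $(\eta'_3,\eta'_4)=(1,0)$, the groups $\U_{\epsilon_b-\epsilon_3,0}$ and $\U_{\epsilon_b-\epsilon_4,1}$, $b=1,2$, lie in $\cP_x$ and fix $t^\xi$ and $t^{\eta'}$. Conjugation by them keeps the first four components of $u$, and adds arbitrary multiples of these to the fifth. So we can remove the fifth component, unless the first four vanish.

In all cases either only the first four roots occur, or only the fifth. Together with $\alpha$ they span a space of dimension at most $3$. Levi subgroups of semisimple rank at most $4$ have factors of types $A$ and $D_4$, which are even. So Proposition \ref{torus} applies.
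\end{proof}

\subsection{Type $E_6$}

The coweights $\varpi_1,\varpi_6$ are minuscule, and $\varpi_2=\theta$. By Corollary \ref{minus} and Lemma \ref{theta} they are good, and Proposition \ref{mid} applies to them. So the remaining fundamental coweights
$$
\varpi_3=2\varpi_1-\alpha_1,\qquad\varpi_4=2\varpi_2-\alpha_2,\qquad\varpi_5=2\varpi_6-\alpha_6
$$
are good too. By Lemma \ref{cut}, $E_6$ is pure.

\subsection{Type $E_7$}

The coweight $\varpi_7$ is minuscule, and $\varpi_1=\theta$. As above, these two are good, and so are $\varpi_6=2\varpi_7-\alpha_7$ and $\varpi_3=2\varpi_1-\alpha_1$.

\begin{lemma}
In type $E_7$, the coweight $\varpi_2$ is good and the pair $(\alpha_2,\varpi_2)$ is even.
\end{lemma}

\begin{proof}
Apply Lemma \ref{normal} with $\xi=\varpi_2$.

Let $x=0$. The product (\ref{u}) runs over the seven roots in which $\alpha_2$ has coefficient $2$. It is a vector group, on which ${\rm K}$, of type $A_6$, acts by a standard representation. A Borel subgroup can move any vector into a weight space. So all points have rank at most $1$, and Proposition \ref{torus} i) applies.

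Let $x=\alpha_2/2$. Then $\xi-x=\varpi_4/2$, and ${\rm K}$ has type $A_1\times A_2\times A_3$. The root of the first factor is $\alpha_2$. The product (\ref{u}) runs over the eight roots in which $\alpha_4$ has coefficient $3$, and the three roots in which it has coefficient $4$. Each of them occurs once. The product is a vector group, isomorphic as a module over ${\rm SL}_2\times{\rm SL}_3\times{\rm SL}_4$ to
$$
(\C^2\otimes\C^4)\oplus\C^3.
$$
The first component of $u$ lies in $\C^2\otimes E$ for some plane $E\subset\C^4$. The Borel subgroup of ${\rm SL}_4$ moves $E$ to a coordinate plane. The four roots of $\C^2\otimes E$ then span a space of dimension $3$, which contains $\alpha_2$. Independently, the Borel subgroup of ${\rm SL}_3$ moves the second component into a weight space.

So all points have rank at most $4$. Levi subgroups of semisimple rank at most $5$ have factors of types $A$, $D_4$ and $D_5$. They are even by Corollary \ref{minus} and Proposition \ref{D5}. So Proposition \ref{torus} ii) applies.
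\end{proof}

By Proposition \ref{mid}, the coweight $\varpi_4=2\varpi_2-\alpha_2$ is good. This leaves only $\varpi_5$.

The proper Levi subgroups of $E_7$ have factors of types $A$, $D$ and $E_6$, so they are pure. If $E_7$ were not pure, Proposition \ref{fund} would give a triangle with all three sides equal to $\varpi_5$. But the sum of the sides of a triangle lies in the coroot lattice, and $3\varpi_5$ does not. Theorem \ref{main} is proved.

\subsection{Proof of Theorem \ref{rest}}\label{last}

i) We may assume that $\G$ is simple. Let $\theta$ be the highest root and $\alpha_i$ a short simple root. Let $\mu$ be a positive multiple of $\varpi_i$ in the coroot lattice. The element $x_\theta(t^{-1})$ fixes $t^{-\mu}$, and moves $[1]$ to a point of $\Gr_{\theta^\vee}$. So $\Gr_{c(\mu,\theta^\vee,-w_0\mu)}$ is non-empty.

The number of its top components is the multiplicity of $V_\mu$ in $V_{\theta^\vee}\otimes V_\mu$. By \cite{PRV}, this is the dimension of the space of zero weight vectors $v\in V_{\theta^\vee}$ with
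$$
e_j^{\langle\alpha_j,\mu\rangle+1}v=0\qquad\mbox{for all }j,
$$
where the $e_j$ are the Chevalley generators for $\G^L$. Such a vector is killed by $e_j$ for $j\neq i$. It is also killed by $e_i$, since $\theta^\vee$ is the highest short root of $\G^L$ and the long root $\alpha_i^\vee$ is not a weight of $V_{\theta^\vee}$. Hence $v=0$.

ii) In type $E_8$, Lemma \ref{theta} and Proposition \ref{mid} show that $\varpi_8=\theta$ and $\varpi_7=2\varpi_8-\alpha_8$ are good. For $\xi=\varpi_1$ and $x=0$, the product (\ref{u}) is the $14$-dimensional vector representation of ${\rm K}$, which has type $D_7$. A Borel subgroup moves any vector into the sum of two opposite weight spaces. So all points have rank at most $2$, and $\varpi_1$ is good by Proposition \ref{torus}. Sums of these three coweights are then good by Lemma \ref{cut}.

Suppose that at most two sides of an $n$-gon are not good, and $n>3$. Cut off a triangle formed by two adjacent sides, one of them good and, if possible, the other not. The remaining polygon satisfies the same hypothesis. By Lemma \ref{cut} and induction on $n$, the defect is zero.

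Finally, all proper Levi subgroups of $E_8$ are pure by Theorem \ref{main}. So the last claim follows from Proposition \ref{fund}. Theorem \ref{rest} is proved.

\end{document}
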